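\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\nopagebreak[4]}
\newcommand{\qed}{\nopagebreak[4]\hspace{.2cm}$\square$\medskip}
\newcommand{\R}{{\mathbf R}}
\newcommand{\bdry}{\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\interior}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\title{\bf Tameness and the decay of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $N$ be a complete negatively curved 3-manifold with finitely generated fundamental group. Suppose its curvature at large distance $r$ from a basepoint is at most $-k(r)$, where $k$ is positive and non-increasing. We show that this bound forces $N$ to be tame if and only if $\int^\infty rk(r)\,dr=\infty$. In particular:
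\begin{enumerate}
\item $N$ is tame if its curvature is at most $-1$, with no lower bound assumed, and
\item $N$ need not be tame if its curvature lies in $[-1,0)$.
\end{enumerate}
Thus Marden's conjecture holds without pinching, and fails in non-positive curvature.
\end{abstract}

\section{Introduction}

A 3-manifold is \emph{tame} when it is homeomorphic to the interior of a compact one. Brock, Bromberg, Evans and Souto proved that an algebraic limit of geometrically finite hyperbolic 3-manifolds is tame if it has non-empty conformal boundary \cite{BBES}. Their hypotheses have since been removed in stages. Brock and Souto treated all such limits \cite{BS}. Agol \cite{Ag1} and Calegari and Gabai \cite{CG} proved Marden's conjecture that every complete hyperbolic 3-manifold with finitely generated fundamental group is tame. Bowditch extended this to pinched negative curvature \cite{Bow}. The following cases are recorded as open by Belegradek \cite[Question 2.6]{Bel}.

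\begin{quest}\label{quest}
Let $N$ be a complete Riemannian 3-manifold with finitely generated fundamental group. Must $N$ be tame if {\rm (a)} $\sec\le -1$, {\rm (b)} $-1\le\sec\le 0$, or {\rm (c)} $\sec\le 0$?
\end{quest}

We answer all three by finding the rate of decay of curvature at which tameness breaks down. Write $r$ for the distance to a basepoint, and let $k\colon[0,\infty)\to(0,\infty)$ be non-increasing.

\begin{theorem}\label{thm:tame}
Suppose $\int_0^\infty rk(r)\,dr=\infty$. Let $N$ be a complete negatively curved 3-manifold with finitely generated fundamental group, and assume $\sec\le -k(r)$ outside a compact set. Then $N$ is tame.
\end{theorem}

\begin{theorem}\label{thm:wild}
Suppose $\int_0^\infty rk(r)\,dr<\infty$. Then there is a complete orientable 3-manifold $N$ of bounded negative curvature, with $\sec\le -k(r)$ outside a compact set, that is not tame. Its fundamental group is the free product of a closed surface group and a free group of finite rank.
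\end{theorem}

Taking $k=1$ in the first theorem, and rescaling an example from the second, we obtain the following.

\begin{cor}
The answer to Question~\ref{quest} is yes in case {\rm (a)} and no in cases {\rm (b)} and {\rm (c)}.
\end{cor}

The same integral appears in Eberlein and O'Neill's criterion for visibility \cite{EO}. Our proof of Theorem~\ref{thm:tame} uses the hyperbolic case, through (T2) below, and is not a new proof of that case. We do not decide whether (c) has a positive answer when $\pi_1(N)$ is freely indecomposable.

\head{Barriers.} Without a lower curvature bound there is no Margulis lemma, and so no thick-thin decomposition with which to locate surfaces or to cut off cusps. We work instead in the complement of a suitable compact set. Assume for now that $N$ is as in Theorem~\ref{thm:tame}, and is orientable, non-compact and not simply connected.

A \emph{barrier} is a compact connected smooth 3-dimensional submanifold $K\subset N$ such that
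\begin{enumerate}
\item $\pi_1(K)\to\pi_1(N)$ is onto, and no component of $N\setminus K$ is bounded, and
\item at each point of $\bdry K$, the \emph{exterior} $N\setminus\interior K$ is strictly convex in at least one direction.
\end{enumerate}

\begin{theorem}\label{thm:barrier}
Either $N$ is tame, or every compact subset of $N$ can be carried into a barrier by a compactly supported isotopy.
\end{theorem}

For a compact connected set $A$ and an end $e$, let $g_e(A)$ be the least genus of a closed connected surface in $N\setminus A$ that separates $A$ from $e$.

\begin{theorem}\label{thm:genus}
For every barrier $K$ and end $e$ we have $g_e(K)\le\max\{1,b_1(N)\}$.
\end{theorem}

\begin{theorem}\label{thm:product}
Let $K$ be a barrier, and let $e$ be the only end of some component of its exterior. If $g_e(A)=g_e(K)$ for all compact connected $A\supset K$, then $e$ has a neighborhood homeomorphic to $F\times[0,\infty)$, with $F$ a closed surface.
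\end{theorem}

\head{Proof:} \emph{(of Theorem~\ref{thm:tame}).} By Tucker's criterion \cite{Tu}, a $P^2$-irreducible 3-manifold is tame if and only if each component of the complement of each compact polyhedron has finitely generated fundamental group. So tameness descends from finite covers, and we may assume $N$ is orientable. The compact and simply connected cases are trivial.

Since $H_2(N)$ is finitely generated by (T1) below, $N$ has finitely many ends. Suppose $N$ is not tame. Each $g_e$ is monotone and isotopy invariant, so it is bounded by Theorems~\ref{thm:barrier} and~\ref{thm:genus}. Choose $A$ that separates the ends from one another and maximizes every $g_e$, and isotope it into a barrier. By Theorem~\ref{thm:product} every end is a product, a contradiction. \qed

The outline comes from the hyperbolic case. Pulling the boundary of a tame cover tight around an obstacle is the method of Calegari and Gabai \cite{CG}; see also \cite{Ag1}. Soma straightens such surfaces in a cover of the complement of the obstacle \cite{Som}, and Choi uses boundaries that are convex in one direction \cite{Ch}. The use of Gabai's theorem and of meridians follows Souto \cite{Sou}. In our argument the Margulis lemma is replaced by the malnormality of a retract (Lemma~\ref{lem:malnormal}). Cusps are replaced by products that run out an end, of the kind studied by Cremaschi \cite{Cr}.

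\head{Wild ends.} For Theorem~\ref{thm:wild} we find a link in a fibered 3-manifold whose complement is not fibered in the given class. The infinite cyclic cover of the complement has infinitely generated fundamental group, which becomes finitely generated once finitely many meridians are killed. A slowly varying conformal factor makes the cusps of this cover spread like Euclidean cones. The meridians can then be killed in negative curvature, by a surgery modeled on the Gromov--Thurston $2\pi$ theorem (see \cite{BlH}).

\head{Plan of the paper.} Section~\ref{sec:prelim} collects background and straightens surfaces in the presence of a barrier. Theorems~\ref{thm:genus} and~\ref{thm:product} are proved in sections~\ref{sec:genus} and~\ref{sec:product}. Section~\ref{sec:wild}, which can be read on its own, contains the examples. Barriers are constructed in section~\ref{sec:barrier}.

\section{Preliminaries}\label{sec:prelim}

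Except in section~\ref{sec:wild}, $N=X/\Gamma$ satisfies the hypotheses of Theorem~\ref{thm:tame}, is orientable and non-compact, and has $\Gamma\ne1$. Its universal cover $X$ is diffeomorphic to $\R^3$, so $N$ is aspherical and irreducible. Replacing $k(r)$ by a small multiple of $\int_r^{r+1}k$, we assume that $k$ is continuous and that $\sec\le-k(r)$ everywhere. Fix a smooth function $\rho$ on $N$ with $r+1\le\rho\le r+2$ and $|d\rho|\le2$.

\head{Results from topology.} A subsurface is \emph{essential} if none of its boundary curves bounds a disk. We use the following facts about orientable 3-manifolds.
\begin{enumerate}
\item[(T1)] If $\pi_1(V)$ is finitely generated and $C\subset\bdry V$ is a compact surface, there is a compact submanifold of $V$ containing $C$ whose inclusion is an isomorphism on $\pi_1$ \cite{Sc,McC}. In particular $\pi_1(V)$ is finitely presented.
\item[(T2)] If a cover of a compact irreducible 3-manifold has finitely generated fundamental group, its interior is tame. This is Simon's conjecture, proved by Long and Reid \cite[Sec.~9]{Can}.
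\item[(T3)] In a compact 3-manifold, a class represented by a map of a closed surface of genus $g$ is represented by an embedded surface whose components have genus at most $\max\{1,g\}$ \cite[Cor.~6.18]{Ga}.
\item[(T4)] Let $V$ be compact and irreducible with incompressible boundary. Let $\Sigma(V)$ be the union of those components of its characteristic submanifold that are $I$-bundles over surfaces of negative Euler characteristic. If $P$ is a compact connected surface with $\chi(P)<0$, then each $\pi_1$-injective map of pairs $(P\times I,P\times\bdry I)\to(V,\bdry V)$ is homotopic into $\bdry V$ or into $\Sigma(V)$. An embedded product joining different boundary components, with essential base of negative Euler characteristic, is isotopic into $\Sigma(V)$ \cite{JS,Jo}.
\item[(T5)] If $V$ is compact and irreducible, $F\subset\bdry V$ is a component of positive genus, and $\pi_1(F)\to\pi_1(V)$ is an isomorphism, then $V\cong F\times I$ \cite[Thm.~10.2]{He}.
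\end{enumerate}

\head{Manifolds over a barrier.} Fix a barrier $K$. Since $\pi_1(K)\to\Gamma$ is onto, every closed surface in the exterior separates $N$, and each component of the exterior has connected boundary.

A \emph{manifold over $K$} is a complete connected Riemannian 3-manifold $Z$, possibly with boundary, together with a local isometry $\pi\colon Z\to N$ that identifies a neighborhood of each boundary point with an open subset of the exterior of $K$. The components of the exterior are examples.

Alexander, Berg and Bishop proved that a Riemannian manifold with boundary is locally CAT$(\kappa)$ if the bound $\sec\le\kappa$ holds for interior planes and for those tangent planes to the boundary along which the manifold is concave in every direction \cite{ABB}. By condition (2), $Z$ has no boundary planes of this kind. Hence its universal cover $\wt Z$ is CAT$(0)$, and a convex subset of $\wt Z$ on which $\sec\le-\kappa$ is CAT$(-\kappa)$; see \cite{BH} for background. In particular $\wt Z$ contains no flat strip. For $h\in\pi_1(Z)$ we write $d_h(z)=d(z,hz)$. This is a convex function on $\wt Z$.

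\begin{lem}\label{lem:axis}
Let $h\neq1$ lie in the kernel of $\pi_*\colon\pi_1(Z)\to\Gamma$. Then $h$ has an axis that meets $\bdry\wt Z$, and the centralizer of $h$ is infinite cyclic.
\end{lem}

\head{Proof:} Every segment $[z,hz]$ meets $\bdry\wt Z$, for otherwise it projects to a null-homotopic geodesic loop in $N$. So a non-empty sublevel set $C=\{d_h\le D\}$ lies over a compact subset of $N$. This has two consequences. First, $C$ is CAT$(-\kappa)$ for some $\kappa>0$. Second, $d_h$ is bounded away from zero on $C$. Indeed, over a small ball $B\subset N$ each component of $\pi^{-1}(B)$ is a copy of $B$ or of the half-ball $B\setminus\interior K$, so short loops over a compact set are contractible in $Z$.

An isometry of a proper CAT$(-\kappa)$ space with displacement bounded away from zero has a unique axis. The centralizer acts freely and properly on this axis, so it is infinite cyclic. \qed

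\head{Straight surfaces.} We also write $\rho$ for its pullbacks to $Z$ and $\wt Z$.

\begin{lem}\label{lem:triangle}
Each geodesic triangle in $\wt Z$ bounds a Lipschitz disk on which $\int k(\rho)\,dA\le\pi$.
\end{lem}

\head{Proof:} A triangle with a vertex on the opposite side bounds a disk of zero area, and we assign it defect zero. For any other triangle, let the \emph{defect} be $\pi$ minus the sum of its Alexandrov angles. It lies in $[0,\pi]$.

Cut such a triangle by joining a vertex to the midpoint of the opposite side. The two angles at the midpoint sum to at least $\pi$, and the two at the vertex sum to at least the original angle. So the total defect does not increase. If we always bisect a longest side, of length $L$, then each new edge has length at most $\sqrt3L/2$. After finitely many cuts, therefore, all non-degenerate triangles have diameter less than $1/4$.

Let $v$ be a vertex of one of them, and put $\kappa=k(r(v)+1/2)$. The ball of radius $1/2$ about $v$ is CAT$(-\kappa)$, and $k(\rho)\le\kappa$ on it. By Reshetnyak's majorization theorem \cite{Re}, the triangle is filled in this ball by a 1-Lipschitz image of its comparison triangle of curvature $-\kappa$. By Gauss--Bonnet and angle comparison, $\kappa$ times the area of the comparison triangle is at most the defect. Now sum over the triangles. \qed

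Choose $j_0\ge10$, depending on $K$, so that
\begin{equation}\label{eq:far}
d(K,\{\rho\ge t\})\ge 3t/4\qquad\text{for all }t\ge j_0.
\end{equation}
Coning in $X$ shows the following for $t\ge j_0$.
\begin{itemize}
\item[($\ast$)] \emph{A loop in $\{\rho=t\}$ of length at most $t/10$ that is null-homotopic in $N$ bounds a disk in $\{\rho<2t\}\setminus K$.}
\end{itemize}
The next lemma is the only place where the divergence of the integral is used.

\begin{lem}\label{lem:levels}
Given $b\ge1$ there are numbers $R(j)$, $j\ge j_0$, with the following property. Let $Z$ be a manifold over $K$, and let $S$ be a closed orientable surface without sphere components and of total genus at most $b$. Then every map $S\to Z$ is homotopic to a smooth map $f$ such that, for each $j\ge j_0$ and a set of $t\in[j,R(j)]$ of positive measure, $\{\rho\circ f=t\}$ is a 1-manifold whose image has total length at most $t/j$.

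If $m\subset S$ is an essential simple closed curve whose class has an axis in $\wt Z$, we may also require that a lift of $f|_m$ stay within distance $1$ of a unit-speed parametrization of the axis.
\end{lem}

\head{Proof:} Give each component of genus $g$ a one-vertex triangulation with $4g-2$ triangles. If $m$ is given, make it an edge and send a lift of the vertex to the axis. Map the edges equivariantly to geodesics, and fill the triangles by Lemma~\ref{lem:triangle}. The result lies in the given homotopy class, since $\wt Z$ is contractible. Push it slightly off $\bdry Z$ and approximate it, uniformly and in $W^{1,2}$, by a smooth map $f$ with $\int k(\rho)\,dA\le4\pi b$.

Let $\ell(t)$ be the length of the image of $\{\rho\circ f=t\}$. The coarea formula gives $\int k(t)\ell(t)\,dt\le8\pi b$. So it suffices to choose $R(j)$ with $\int_j^{R(j)}tk(t)\,dt>8\pi bj$ and to apply Sard's theorem. \qed

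\section{Surfaces of bounded genus}\label{sec:genus}

In this section we prove Theorem~\ref{thm:genus}. We enclose a copy of $K$ by a surface of bounded genus in a manifold over $K$, and then cut the surface away from all the other copies.

Put $b=\max\{1,b_1(N)\}$, and take $R=R(j_0)$ from Lemma~\ref{lem:levels}. Let $Q\subset N$ be a compact connected submanifold whose interior contains $K\cup\{\rho\le2R\}$. Since $\Gamma$ is finitely presented, there is a compact connected submanifold $Q^+$, containing $Q$ in its interior, in which the kernel of $\pi_1(Q)\to\Gamma$ dies.

For each component $E$ of the exterior of $K$, the set $Q^+\cap E$ is connected. Let $\hat E$ be the cover of $E$ corresponding to the image of $\pi_1(Q^+\cap E)$. It contains a copy of $Q^+\cap E$, and in particular a copy of $\bdry E$. Glue each $\hat E$ to $K$ along this copy of $\bdry E$. The result is a manifold $W$ over $K$, with these properties:
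\begin{enumerate}
\item $Q^+$ embeds in $W$, and the only preimage of $\interior K$ in $W$ is $\interior K$ itself.
\item $H=\pi_1(W)$ is finitely generated.
\item The image $\Gamma'$ of $\pi_1(Q)$ in $H$ is mapped isomorphically onto $\Gamma$ by $\pi_*$. It is also the image of $\pi_1(K)$.
\end{enumerate}

\begin{lem}\label{lem:malnormal}
If $h\in H\setminus\Gamma'$, then $\Gamma'\cap h\Gamma'h^{-1}=1$.
\end{lem}

\head{Proof:} Multiplying $h$ on the right by an element of $\Gamma'$, we may assume $\pi_*h=1$ and $h\ne1$. If $\gamma$ and $h^{-1}\gamma h$ both lie in $\Gamma'$, they have the same image in $\Gamma$ and so are equal. By Lemma~\ref{lem:axis}, a non-zero power of $\gamma$ is then a power of $h$. Since $\Gamma$ is torsion-free, $\pi_*\gamma=1$, and so $\gamma=1$. \qed

Let $Y$ be the cover of $W$ corresponding to $\Gamma'$. The pair $K\subset Q$ lifts homeomorphically to a pair $\hat K\subset\hat Q$ in $Y$. Call the other components of the preimages of $K,Q\subset W$ \emph{secondary}. By Lemma~\ref{lem:malnormal}, their fundamental groups map trivially to $\pi_1(Y)$. In particular they are infinite covers, and so are non-compact.

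\head{Proof:} \emph{(of Theorem~\ref{thm:genus}).} Apply (T1) to each pair $(\hat E,\bdry E)$. This gives a compact submanifold $W'\subset W$, with $K$ in its interior, whose inclusion is an isomorphism on $\pi_1$. Since $W$ is aspherical, we may fill in boundary spheres and assume $W'$ is irreducible. By (T2), the interior of its preimage in $Y$ is tame. So $\hat K$ lies in the interior of a compact submanifold $B\subset Y$ with $\pi_1(B)\cong\Gamma$. The total genus of $\bdry B$ is at most $b_1(B)\le b$.

The components of $Y\setminus\interior\hat K$ are manifolds over $K$, and are aspherical. Let $S$ be $\bdry B$ with any spheres discarded. Apply Lemma~\ref{lem:levels} in these components to get a map $f\colon S\to Y\setminus\interior\hat K$ and a level $t\in[j_0,R]$ of total length at most $t/10$.

Let $S_0$ be the set of points of $\{\rho\circ f\le t\}$ that map to secondary components over $Q$. It is a union of components of $\{\rho\circ f\le t\}$. Each boundary curve of $S_0$ is null-homotopic in $Y$, and hence in $N$. By ($\ast$) it bounds a disk in $Q\setminus K$, which lifts to the secondary component containing the curve. Delete $S_0$ and attach these disks. We obtain a map $f'\colon S'\to Y$ of a closed surface whose components have genus at most $b$. Its image misses the entire preimage of $\interior K\subset N$.

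We now check its homology class. As $H_3(Y)=H_3(N)=0$, a 2-cycle $z$ that bounds in $Y$ has a well-defined winding number $w(z,y)$ at interior points $y$ off $z$, namely the local degree of a bounding chain. It is locally constant and vanishes outside a compact set. Fix $o\in\interior K$, with lift $\hat o\in\hat K$. Then $w(f,\hat o)=w(\bdry B,\hat o)=1$.

The difference of the cycles $f$ and $f'$ is a sum of cycles, each lying in a secondary component over $Q$. Such a cycle lifts to the contractible space $\wt W$, where it misses the preimage of $\hat K$. That preimage is connected and non-compact, so the winding number of the lift vanishes on it. Hence $f'$ bounds, and $w(f',\hat o)=1$. At every other preimage of $o$ the winding number of $f'$ is zero, since the secondary components over $K$ are non-compact and $f'$ misses their interiors.

Thus $\pi\circ f'$ bounds a chain in $N$ of degree one at $o$. A proper ray from $o$ to $e$ therefore has non-zero intersection number with some component of $\pi\circ f'$. Push this component off $\bdry K$ and apply (T3) in a compact part of $N\setminus K$. We get a connected embedded surface of genus at most $b$ in $N\setminus K$ that has non-zero intersection number with the ray. It separates $K$ from $e$. \qed

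\section{Meridians and products}\label{sec:product}

Let $E$ be a component of the exterior of a barrier $K$, and let $F\subset E$ be a closed incompressible surface. A \emph{meridian} of $F$ is an essential simple closed curve on $F$ that is null-homotopic in $N$. Our first task is to show that each meridian overlaps a part of $F$ that can be homotoped into a fixed compact set.

\begin{lem}\label{lem:meridian}
Given $E$ and $g$ there is an $R$ with the following property. If $F\subset E$ is incompressible of genus $g$ and $m$ is a meridian of $F$, then $F$ has a connected essential subsurface $P$ such that
\begin{enumerate}
\item $\chi(P)<0$,
\item $m$ cannot be homotoped off $P$ in $F$, and
\item up to conjugacy in $\pi_1(E)$, the group $\pi_1(P)$ is carried by a connected subset of $E\cap\{\rho\le R\}$.
\end{enumerate}
\end{lem}

\head{Proof:} By Lemma~\ref{lem:axis} we have $g\ge2$, and $m$ has a unit-speed axis $\gamma$ with $\gamma(0)\in\bdry\wt E$. Take $f\colon F\to E$ from Lemma~\ref{lem:levels}. Parametrize a lift $\wt m\subset\wt F$ so that $d(\wt f(\wt m(s)),\gamma(s))\le1$.

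Fix $j\ge j_0$ and a level $t\in[j,R(j)]$ of length at most $t/j$ that is transverse to $m$. Let $P_0$ be the component of $\{\rho\circ f\le t\}$ containing $m(0)$. By (\ref{eq:far}), if $\wt m(s)$ lies over $\bdry P_0$ then $|s|\ge t/2$.

\smallskip
\emph{Claim: no lift $\wt\beta$ of a component of $\bdry P_0$ is met by $\wt m$ at both a negative and a positive parameter.}
\smallskip

Otherwise there is an arc $\alpha=\wt m[s_-,s_+]$, with $s_-<0<s_+$, that meets $\wt\beta$ only in its endpoints. The images of these endpoints in $\wt E$ are at least $t-2$ apart. If $\wt\beta$ is a circle, they are at most $t/j$ apart. The same holds if $\wt\beta$ is a line. For then the endpoints lie within one period of $\wt\beta$, since otherwise $\alpha$ would cross its translate along $\wt\beta$, and $m$ is simple. This contradiction proves the claim.

By the claim, no boundary curve of $P_0$ bounds a disk containing $P_0$. Adding to $P_0$ its complementary disks therefore gives an essential subsurface $P$, which satisfies (3) with $R=R(j)$. By ($\ast$) and incompressibility, no boundary curve of $P$ is a meridian, so none is homotopic to $m$. Let $\wt P$ be the lift containing $\wt m(0)$. If $m$ could be homotoped off $P$, both ends of $\wt m$ would lie beyond a single boundary line of $\wt P$, contrary to the claim. This proves (2).

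It remains to find $J$, independent of $F$ and $m$, such that $P$ is not an annulus for some $j\le J$. Suppose there is none. Then there are pairs $(F_n,m_n)$, with axes $\gamma_n$, for which $P$ is an annulus for all integers $j\in[j_0,n]$. For fixed $n$ the surfaces $P_0$ are nested, so the strips $\wt P$ have a common stabilizer $\langle\beta_n\rangle$. The line $\wt m_n$ leaves each strip in both directions. So for each $j$ there are parameters $s_-<0<s_+$ with
\begin{equation}\label{eq:neck}
d_{\beta_n}(\gamma_n(s_\pm))\le t/j+2,\qquad |s_\pm|\ge d(\pi\gamma_n(s_\pm),K)\ge t/2,\qquad t\in[j,R(j)].
\end{equation}

Taking $j=j_0$ (which we may assume is an integer), convexity bounds $d_{\beta_n}(\gamma_n(0))$ by a constant $C$. The points $\gamma_n(0)$ lie over the compact set $\bdry E$. After conjugating and passing to a subsequence, we may assume that $\beta_n=\beta$ and that $\gamma_n$ converges to a geodesic line $\gamma_\infty$. By (\ref{eq:neck}) and convexity,
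$$d_\beta(\gamma_n(s))\le C+6|s|/j\qquad\text{for }|s|\le j/2\text{ and }n\ge j.$$
So $d_\beta$ is bounded on $\gamma_\infty$. Since there are no flat strips, $\gamma_\infty$ is an axis of $\beta$, and is the whole set on which $d_\beta$ is minimal. Convexity, and compactness modulo $\beta$ of the unit neighborhood of the axis, now give $d_\beta\ge c\,d(\cdot,\gamma_\infty)$ for some $c>0$. The axis lies over a compact subset of $N$. So (\ref{eq:neck}) yields $t/j+2\ge c(t/2-C')$ for a constant $C'$, which is false for large $j$. \qed

\head{Proof:} \emph{(of Theorem~\ref{thm:product}).} Let $E$ be the component of the exterior that contains $e$, and let $g=g_e(K)$. We have $g\geq1$, since $K$ does not lie in a ball. By hypothesis there are disjoint surfaces $F_1,F_2,\ldots\subset E$ of genus $g$ that exit $e$ in order, each separating $K$ from $e$. They are incompressible in $E$, because $g$ is minimal. Let $V_{ij}$ be the region between $F_i$ and $F_j$, and $V_0$ the region between $\bdry E$ and $F_1$. We may assume that $V_0$ contains $E\cap\{\rho\le R\}$, with $R$ as in Lemma~\ref{lem:meridian}.

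\smallskip
\emph{Step 1. No $I$-bundle over a surface of negative Euler characteristic is embedded in $E$ so as to meet some $F_i$ exactly in its horizontal boundary, an essential subsurface.}

Otherwise, replace that subsurface by the vertical boundary of the bundle. The new surface is homologous to $F_i$, has no sphere components, and has larger Euler characteristic. One of its components separates $K$ from $e$ and has genus less than $g$, which is impossible.

It follows that $\Sigma(V_{ij})$ is a product $\Phi_{ij}\times I$, possibly empty, running from $F_i$ to $F_j$.

\smallskip
\emph{Step 2. After passing to a subsequence, the products $\Sigma(V_{i,i+1})$ fit together to form a properly embedded product $\Phi\times[1,\infty)$, with $\Phi\times\{i\}\subset F_i$.}

By Ramsey's theorem we may assume that all the $\Phi_{ij}$ are homeomorphic. Let $i<l<j$, and isotope $F_l$ to meet the vertical boundary of $\Sigma(V_{ij})$ minimally. Then $F_l$ meets $\Sigma(V_{ij})$ in incompressible surfaces, which we may take to be levels \cite[Prop.~3.1]{Wa}. By Step~1 there is exactly one level in each component. So $F_l$ cuts $\Sigma(V_{ij})$ into two products, which by (T4) are isotopic into $\Sigma(V_{il})$ and $\Sigma(V_{lj})$.

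If every component of a compact surface has negative Euler characteristic, an essential subsurface homeomorphic to the whole is isotopic to the whole. Hence the top of $\Sigma(V_{il})$ is isotopic in $F_l$ to the bottom of $\Sigma(V_{lj})$. Adjusting the products $\Sigma(V_{i,i+1})$ one after another gives Step~2.

\smallskip
\emph{Step 3. No meridian of $F_2$ is disjoint from $\Phi\times\{2\}$.}

Let $m$ be a meridian of $F_2$, and take $P\subset F_2$ from Lemma~\ref{lem:meridian}. Consider the Bass--Serre tree of the splitting of $\pi_1(E)$ along the $F_i$. The group $\pi_1(P)$ fixes an edge of type $F_2$ and a vertex of type $V_0$. It therefore fixes a shortest path from this edge to a vertex of that type.

Two consecutive edges of the same type $F_i$ on this path would give a map of $P\times I$ into an adjacent region $V_{l,l+1}$, with both ends in $F_i$, that is not homotopic into the boundary. This is excluded by (T4) and Step~1. So the path runs straight through a vertex of type $V_{12}$ to an edge of type $F_1$. In other words, $P$ is homotopic in $V_{12}$ into $F_1$. By (T4), $P$ is isotopic in $F_2$ into $\Phi\times\{2\}$. Since $m$ cannot be homotoped off $P$, it meets $\Phi\times\{2\}$.

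\smallskip
\emph{Step 4. The region $E_2$ beyond $F_2$ is a product.}

Let $G$ be the closure of a component of $F_2\setminus\Phi\times\{2\}$, and consider the properly embedded surface
$$G^+=G\cup\bigl(\bdry G\times[2,\infty)\bigr)\subset N.$$
By Step~3 and the loop theorem, $G^+$ is $\pi_1$-injective in $N$. It misses $K$, which carries $\Gamma$, so it separates $N$. Let $O_G$ be the side that does not contain $K$. Then $\Gamma$ is an amalgamated product over $\pi_1(G)$ in which the other factor is all of $\Gamma$. Hence $\pi_1(G)\to\pi_1(O_G)$ is an isomorphism.

The region $E_2$ is obtained by gluing the $O_G$ to $\Phi\times[2,\infty)$ along $\bdry\Phi\times[2,\infty)$. By van Kampen's theorem, $\pi_1(F_2)\to\pi_1(E_2)$ is onto. As the $F_j$ are incompressible, each map $\pi_1(F_2)\to\pi_1(V_{2j})$ is an isomorphism, and $V_{2j}$ is a product by (T5). A closed incompressible surface in a product is isotopic to a level. So each $V_{j,j+1}$ with $j\ge2$ is a product, and $E_2\cong F_2\times[0,\infty)$. \qed

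\section{Wild ends in negative curvature}\label{sec:wild}

This section is devoted to Theorem~\ref{thm:wild}.

\head{Fibering after filling.} The Whitehead link complement contains a twice-punctured disk $F$, which may be taken totally geodesic. Cut along $F$. The cusps are cut into three annuli. One joins the two copies of a puncture $p_0$, and each of the others joins the punctures $p_1$ and $p_2$ within one copy of $F$. Reglue by the rotation of $F$ that exchanges $p_0$ and $p_1$. The result is an orientable hyperbolic manifold $Q_0$ of finite volume \cite{Ad}.

The three annuli now form a single cusp, which $F$ meets in three parallel curves with signs $+,-,+$. Let $\mu$ be their slope, and let $\phi_0\in H^1(Q_0;{\mathbf Z})$ be dual to $F$. Then $\phi_0(\mu)=0$, and $\phi_0$ is non-zero on the cusp. The Thurston norm \cite{Th2} of $\phi_0$ is $x_{Q_0}(\phi_0)=1$, since it is a positive integer and $\chi(F)=-1$. We use the same name for pullbacks of $\phi_0$ and for their extensions over fillings.

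\begin{lem}\label{lem:fiber}
For each sufficiently large $m$ there are a finite cover $Q\to Q_0$ and a closed manifold $M$, obtained by filling each cusp of $Q$ along a lift of $\mu^m$, with the following property. Arbitrarily close to $\phi_0$ there are classes $\phi\in H^1(M;{\mathbf Q})$ whose kernel in $\pi_1(M)$ is a closed surface group, and whose kernel in $\pi_1(Q)$ is not finitely generated.
\end{lem}

\head{Proof:} For large $m\geq4$, the orbifold obtained by filling $Q_0$ along $\mu^m$ is hyperbolic \cite{Th1}. By Selberg's lemma it has a finite manifold cover. Agol's theorem says that any non-zero rational class on a closed hyperbolic 3-manifold pulls back, in some finite cover, to a limit of fibered classes (\cite{Ag2,Ag3}; see \cite[Sec.~1]{FK}). So we may choose a manifold cover $M$, of degree $d$ say, in which $\phi_0$ is such a limit. Let $c_1,\ldots,c_n\subset M$ be the curves lying over the singular locus, and let $Q$ be their complement.

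Consider the continuous homogeneous function
$$D(\phi)=x_Q(\phi)-\sum_i|\phi(c_i)|-x_M(\phi)$$
on $H^1(M;\R)$. The norm is multiplicative under finite covers \cite[Cor.~6.13]{Ga}, so $x_Q(\phi_0)=d$. The preimage of $F$ has $3d/m$ boundary curves, all of them meridians of the $c_i$. Counting them with sign gives $\sum|\phi_0(c_i)|=d/m$. Capping them off gives $x_M(\phi_0)\le d-3d/m$. Therefore $D(\phi_0)\ge 2d/m>0$.

Let $\phi$ be a rational fibered class of $M$ so close to $\phi_0$ that $D(\phi)>0$ and each $\phi(c_i)\ne0$. Rescale it to be primitive. If its kernel in $\pi_1(Q)$ were finitely generated, then $Q$ would fiber in this class, by Stallings' theorem \cite{St}. The boundary of the fiber would consist of $\sum|\phi(c_i)|$ meridians, and capping them off would give a fiber of $M$. Fibers minimize the norm \cite{Th2}, so we would have $D(\phi)=0$, a contradiction. \qed

\head{The conformal factor.} Give the cusp of $Q_0$ coordinates in which the metric is $dt^2+e^{-2t}(dx^2+d\theta^2)$ for $t\ge-1$, and the $\theta$-circles represent $\mu$. Choose a closed 1-form $\omega_0$, representing a non-zero real multiple of $\phi_0$, that equals $dx$ on this cusp. Let $C_0$ be a strict upper bound for $|\omega_0|$ and $|\nabla\omega_0|$ off the region $\{t>1\}$. Fix $\epsilon\in(0,1/4)$ with $\epsilon(C_0+C_0^2)\le1/4$.

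The function $e^{2u}k(e^u/2)$ is integrable on $[0,\infty)$ and tends to zero, because $k$ is monotone and $\int rk(r)\,dr<\infty$. Hence there is a smooth function $\eta\colon[0,\infty)\to(0,\epsilon]$ with $2\int\eta\le\epsilon^2$ and
\begin{equation}\label{eq:eta}
\frac{\eta(u)}{e^{2u}k(e^u/2)}\to\infty\qquad\text{as }u\to\infty.
\end{equation}
(Mollify, multiply by a function that tends to infinity slowly enough, and then by a small constant.) Let $\Psi$ solve $\Psi''=\eta(\Psi)$ with $\Psi(0)=\Psi'(0)=0$. Then $\Psi\ge0$, $|\Psi'|\le\epsilon$ and $0<\Psi''\le\epsilon$ on $\R$.

Next choose a smooth function $w$ on $[0,\infty)$ with $w''>0$ that equals $e^{-t}$ near $0$ and a multiple of $e^t$ for large $t$. We require it to have minimum $w(1)=1/2$, with $w''(1)=2\Psi''(0)$. For $L>0$, consider the metric
$$g_L=e^{2\Psi(x)}\bigl(dt^2+w(t)^2(dx^2+d\theta^2)\bigr),\qquad t\ge0,\quad x\in\R,\quad\theta\in\R/L{\mathbf Z}.$$

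If $\Pi$ is a plane with unit normal $\nu$ for a metric $g$, its curvature in $e^{2u}g$ is
\begin{equation}\label{eq:conformal}
e^{-2u}\bigl(\sec_g(\Pi)-\operatorname{tr}_\Pi\nabla^2u-du(\nu)^2\bigr).
\end{equation}
For $g=dt^2+w^2(dx^2+d\theta^2)$ and $u=\Psi(x)$, the non-zero entries of $\nabla^2u$ in the evident orthonormal frame are $u_{xx}=\Psi''/w^2$ and $u_{tx}=-\Psi'w'/w^2$. So $g_L$ satisfies
\begin{equation}\label{eq:cusp}
-e^{2u}\sec(\Pi)=\frac{(w'\nu_t+\Psi'\nu_x)^2}{w^2}+\frac{w''}{w}(1-\nu_t^2)+\frac{\Psi''}{w^2}(1-\nu_x^2).
\end{equation}
The right side is bounded above. It is also at least $c\Psi''$ for some $c>0$. For bounded $t$ this follows from the last two terms. For large $t$, the first two terms sum to at least $1-|\Psi'|/w\ge1/2$.

\begin{lem}\label{lem:surgery}
For all large $L$, one can replace a solid torus about the circle $\{t=1,\,x=0\}$ by a solid torus in which the $\theta$-circles bound disks, so that the metric remains negatively curved and is unchanged outside a compact subset of $\{t>0\}$.
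\end{lem}

\head{Proof:} Write $g_L=g_B+f^2d\theta^2$, where $g_B$ is a negatively curved metric on the $(t,x)$ half-plane and $f=e^\Psi w$. At $(1,0)$ we have $df=0$. By the choice of $w''(1)$, the Hessian of $f$ there is a positive multiple of $g_B$. So in geodesic polar coordinates $(s,\psi)$ about this point, $g_L$ has the same 2-jet along the circle as a metric
$$ds^2+a(s)^2d\psi^2+b(s)^2d\theta^2,\qquad a=\sinh(\alpha s)/\alpha,\quad b=\cosh(\beta s)/2,$$
with $\alpha,\beta>0$. Interpolating between the two by a cutoff at a small scale changes $g_L$ arbitrarily little in $C^2$. We may therefore assume that the metric has this form for $s\le2\delta$, with $\delta$ independent of $L$.

The curvature operator of any metric $ds^2+a^2d\psi^2+b^2d\theta^2$ is diagonal, with sectional curvatures $-a''/a$, $-b''/b$ and $-a'b'/ab$ on the coordinate planes. Define $s_0<\delta$ by $b(\delta)/(\delta-s_0)=b'(\delta)/2$, and suppose $2\pi/L<b'(\delta)/2$. Choose $a_0>0$ with $0<(a(\delta)-a_0)/(\delta-s_0)<a'(\delta)$. We redefine $a$ and $b$ on $[s_0,\delta]$, leaving them unchanged near $\delta$, so that $a'',b''>0$ on $(s_0,\delta]$ and
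$$a=a_0\cosh(s-s_0),\qquad b=\frac{2\pi}{L}\sinh(s-s_0)\qquad\text{near }s_0.$$
This is possible because, in each case, the slope of the chord lies strictly between the slopes at its ends. The new metric is smooth and hyperbolic near $s=s_0$, where the $\theta$-circles collapse, and is negatively curved throughout. \qed

\head{Proof:} \emph{(of Theorem~\ref{thm:wild}).} The choices so far depend only on $Q_0$ and $k$. Now take $m$ large, and let $Q$, $M$ and $\phi$ be as in Lemma~\ref{lem:fiber}. Every class in $H^1(M;\R)$ is represented on $Q$ by a closed form that is a constant multiple of $dx$ on each cusp, and we may choose this form to depend linearly on the class. So if $\phi$ is close enough to $\phi_0$, a multiple of $\phi$ is represented by a form $\omega$ with these properties:
\begin{enumerate}
\item $|\omega|,|\nabla\omega|\le C_0$ off the regions $\{t>1\}$.
\item On the $i$th cusp, $\omega=\tau_i\,dx$ with $1/2<\tau_i<2$.
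\end{enumerate}
Replace $(t,x,\theta)$ by $(t+\log\tau_i,\tau_ix,\tau_i\theta)$ on the $i$th cusp. The metric keeps its form, $\omega=dx$ on $\{t\ge0\}$, and the bounds in (1) hold off these regions. The period $L_i$ of $\theta$ is at least $m/2$ times its period in $Q_0$. So Lemma~\ref{lem:surgery} applies to every $L_i$ once $m$ is large.

Let $\hat Q$ be the infinite cyclic cover of $Q$ determined by $\phi$, and write $\omega=dh$ on $\hat Q$. As $\phi$ is non-zero on each cusp of $Q$, the cover has finitely many cusps. Each is of the form $[0,\infty)\times\R\times\R/L_i{\mathbf Z}$, and we normalize $x=h$ on it. Replace $e^{-t}$ by $w(t)$ in each cusp, and multiply the resulting complete metric $g$ by $e^{2u}$, where $u=\Psi(h)\ge0$. On the cusps this gives the metrics $g_{L_i}$. Finally, perform the surgery of Lemma~\ref{lem:surgery} in each cusp. Call the resulting complete manifold $N$.

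\smallskip
\emph{Curvature.} Off the cusps, $g$ is hyperbolic and $|du|,|\nabla^2u|\le1/4$. By (\ref{eq:conformal}) and (\ref{eq:cusp}), $N$ has bounded negative curvature, and outside a compact set
$$\sec\le-c\,e^{-2u}\eta(u)$$
for some $c>0$. Since $|du|_g\le1$ everywhere, $e^u$ is 1-Lipschitz in the new metric away from the surgeries. Hence $r\ge e^u/2$ outside a compact set. By (\ref{eq:eta}), we get $\sec\le-k(e^u/2)\le-k(r)$ there once $u$ exceeds some constant. Where $u$ is at most that constant, the curvature is bounded away from zero, while $k(r)\to0$. So $\sec\le-k(r)$ outside a compact set.

\smallskip
\emph{Topology.} After surgery each cusp has infinite cyclic fundamental group, and its $\theta$-circle is null-homotopic in it. Killing the $\theta$-circles in $\pi_1(\hat Q)$ gives the fundamental group of the infinite cyclic cover of $M$, which is a closed surface group. By van Kampen's theorem, $\pi_1(N)$ is the free product of this group with one copy of ${\mathbf Z}$ for each cusp of $\hat Q$.

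The complement in $N$ of the new solid tori is the complement in $\hat Q$ of finitely many solid tori. Its fundamental group maps onto $\pi_1(\hat Q)$, which is not finitely generated. By Tucker's criterion, $N$ is not tame. \qed

\section{Construction of barriers}\label{sec:barrier}

We return to the setting of section~\ref{sec:prelim} and prove Theorem~\ref{thm:barrier}. The first step is to reduce to the interior of a convex core.

\begin{lem}\label{lem:core}
Either $N$ is tame, or there is a minimal non-empty closed convex $\Gamma$-invariant set $X_0\subset X$, and every compact subset of $N$ can be carried into the interior of $N_0=X_0/\Gamma$ by a compactly supported isotopy.
\end{lem}

\head{Proof:} If there is no minimal set, Zorn's lemma gives closed convex invariant sets $C_i$ with $d(x_0,C_i)\to\infty$. A subsequence of the invariant functions $d(\cdot,C_i)-d(x_0,C_i)$ converges to a Busemann function \cite[Sec.~3]{BGS}. Its gradient flow identifies $N$ with the product of $\R$ and a surface with finitely generated fundamental group. So $N$ is tame.

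Suppose then that $X_0$ is minimal. The relative interior $S$ of $N_0$ is a totally geodesic submanifold \cite[Thm.~1.6]{ChG}. Let $p\colon N\to N_0$ be the nearest point retraction. The open set $U=p^{-1}(S)$ is a copy of the normal bundle of $S$. We claim that for compact sets $A_0\subset U$ and $A\subset N$, there is a compactly supported isotopy that fixes $A_0$ and carries $A$ into $U$.

Using a partition of unity, build a compactly supported vector field that is locally a non-negative combination of fields pointing along geodesics toward points of $S$. Arrange that it vanishes on $p^{-1}(p(A_0))$ and has a positive coefficient at each point of $p(A)\setminus S$. By convexity, its time-one map $h_2$ carries $p(A)$ into $S$. So $h_2$ carries a neighborhood of $p(A)$ into $U$. Let $h_1$ be a homeomorphism that moves $A$ into this neighborhood by sliding along the rays normal to $N_0$. Since $h_1$ preserves the fibers of $p$, the map $h_1^{-1}h_2h_1$ proves the claim.

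If $\dim S=3$, then $U=S$ and we are done. Otherwise $U$ is a vector bundle over a manifold of dimension at most two with finitely generated fundamental group, so $U$ is tame. Apply the claim repeatedly to stretch $U$ over an exhaustion of $N$, each time fixing a larger compact part of $U$. The limit is a homeomorphism $U\to N$, so $N$ is tame. \qed

\head{Proof:} \emph{(of Theorem~\ref{thm:barrier}).} By Lemma~\ref{lem:core}, it suffices to find a barrier containing a given compact set $A\subset\interior N_0$. We may assume that $A$ is connected, carries $\Gamma$, and contains the closure of an open ball $O$. Call a boundary point of a domain \emph{good} if the exterior of the domain is strictly convex there in some direction.

\smallskip
\emph{Tubes.} In Fermi coordinates $(s,z)$ along a geodesic segment in $X$, consider the region $|z|\le\epsilon\cosh(Cs)$. A longitudinal curve on its boundary, in the direction of a parallel unit normal field $v$, has outward normal acceleration
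$$\epsilon\cosh(Cs)\bigl(C^2+\sec(v,\bdry_s)\bigr)+O(\epsilon^2).$$
This is positive if $C$ is large and then $\epsilon$ is small. Capping the ends, we see that the segment lies in the interior of a smooth ball whose boundary is good outside any prescribed neighborhoods of the endpoints. Call such a ball, or its image in $N$, a \emph{tube}.

Let $O_0\subset X$ be the preimage of $O$, and let $O_{n+1}$ be the union of all segments with endpoints in $O_n$. These sets are open, and their union is convex and invariant. By minimality the union is dense in $X_0$, so it equals $\interior X_0$.

By induction on $n$, each point of $O_n$ lies in $O_0$ or in the interior of a tube from a $\Gamma$-finite invariant family with the following property: each boundary point of a tube that is not good lies in $O_0$ or in the interior of another tube. For the inductive step, first choose families for the two endpoints of a segment through the point, and then add a thin tube about the segment. Since $O_0\subset O_1$ and every point of $O_0$ is interior to a segment in $O_0$, each point of $\interior X_0$ lies inside a tube of such a family.

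By compactness, finitely many of these families cover $A$ by the interiors of their tubes. As $O\subset A$, we obtain a locally finite invariant family $\{T_i\}$, with finitely many orbits, in which every boundary point that is not good is interior to some tube. These conditions are open. So after an equivariant perturbation we may assume that the boundaries $\bdry T_i$ are pairwise transverse.

\smallskip
\emph{Smoothing.} Write $T_i=\{u_i\ge0\}$ equivariantly, where $u_i$ is smooth, has $0$ as a regular value, and tends to $-\infty$ at infinity. A point of $\bdry T_i$ is good exactly when $\nabla^2u_i$ is positive on some vector in $\ker du_i$. Let $\chi$ be a cutoff function equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$. The function
$$\Theta_\lambda=\sum_i\chi(u_i)e^{\lambda u_i}$$
descends to a compactly supported function on $N$. Choose a regular value $c_\lambda\in(1/2,1)$. The compact domain $K_\lambda=\{\Theta_\lambda\ge c_\lambda\}$ contains $A$. We claim that its boundary is good for large $\lambda$.

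If not, there are $\lambda\to\infty$ and tangent planes $\Pi_\lambda$ to $\bdry K_\lambda$, at points $q_\lambda$, on which $\nabla^2\Theta_\lambda\le0$. Lift to $X$ and pass to a subsequence so that $(q_\lambda,\Pi_\lambda)\to(q,\Pi)$ and each $a_i=e^{\lambda u_i(q_\lambda)}$ converges. The point $q$ is interior to no tube, so it is good for each tube whose boundary contains it. Summing over those tubes, we have $\sum a_i\ge1/2-o(1)$ and
$$\lambda^{-1}\nabla^2\Theta_\lambda=\sum a_i\bigl(\nabla^2u_i+\lambda\,du_i^2\bigr)+o(1)$$
at $q_\lambda$. Since this form is non-positive on $\Pi_\lambda$, each $i$ with $\lim a_i>0$ has $\Pi=\ker du_i$. By transversality there is exactly one such $i$. Dropping the non-negative terms and passing to the limit gives $\nabla^2u_i\le0$ on $\ker du_i$ at $q$. This contradicts the fact that $q$ is good.

Finally, take the component of $K_\lambda$ that contains $A$, and add its bounded complementary components. The result is a barrier. \qed

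\end{document}
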